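# The Running Time of First-Order Convex Optimization in Nondual Settings

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the arithmetic cost of minimizing a convex function over an $\ell_p$-ball, $1\le p<2$, when its regularity is measured in $\ell_q$, $q\ge2$. Recent work showed that far fewer oracle calls suffice in this setting than mirror descent or accelerated gradient descent use. For general objectives, however, the known methods solve many convex programs per call. We show that nondual geometry also reduces the total running time.

On the $\ell_1$-ball or the simplex, for every $k\le T$, our randomized method has error $\widetilde O(1/\sqrt{kT})$ for Lipschitz objectives and $\widetilde O(1/(kT^2))$ for smooth ones after $T$ calls. It spends $\widetilde O(d+k^2)$ amortized operations per call. Hence the optimal rates $\widetilde O(1/T)$ and $\widetilde O(1/T^3)$ are attained in nearly linear time per call when $d\ge T^2$. In every dimension, the work needed for Lipschitz objectives falls from $d/\varepsilon^2$ to $\widetilde O(d/\varepsilon+\sqrt d/\varepsilon^2)$. The results extend to all Hölder exponents.

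The main tool is a procedure that combines $k$ adaptively chosen Euclidean cuts into one cut whose $\ell_p$-margin is about $k^{1/p}$ times larger, using $\widetilde O(kd+k^3)$ operations.

## 1. Introduction

First-order methods are used in high dimensions because an iteration costs about as much as reading a gradient. Counting oracle calls is therefore a good proxy for their running time. The proxy fails for a method that does heavy computation between calls, and a better oracle bound then need not give a faster algorithm.

**Nondual settings.** Guzmán [Guz15] asked whether the classical rates improve when the feasible set is an $\ell_p$-ball and the objective is regular in $\ell_q$, with $p<q$. Bullins, Guzmán, Martínez-Rubio and Molina [BGMM26] proved that they do for Lipschitz objectives. For $(p,q)=(1,2)$, the optimal error after $T\le d$ calls is $\widetilde\Theta(1/T)$, while mirror descent guarantees $O(1/\sqrt T)$ [NY83]. Their strategy takes exponential time.

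Polynomial-time methods, and the rate $\widetilde O(1/T^3)$ for smooth objectives, followed in [MG26, MBGM26, LGD+26]. These methods query near a Steiner-type center of a localization set, which they estimate by averaging the solutions of many convex programs. They leave open whether nondual geometry can reduce the total work of the classical methods.

**Main results.** We show that it can. Let $1\le p<2\le q$, and let $\kappa\in[1,2]$ be the order of smoothness, with $\kappa=1$ for Lipschitz objectives and $\kappa=2$ for smooth ones. For every $1\le k\le T$, we obtain error

$$
\widetilde O\left(\frac{1}{T^{\frac{3\kappa}{2}-1}\;k^{\kappa(\frac1p-\frac12)}}\right)
\quad\text{with }\widetilde O(T)\text{ oracle calls and }\widetilde O\big(T(d+k^2)\big)\text{ operations},
$$

plus $\widetilde O(T)$ Euclidean projections (Theorem 12). The choice $k=1$ gives the classical rates. The choice $k=T$ gives the exponent $\kappa(1+1/p)-1$ of the lower bounds in [GN15, Guz15]. On the $\ell_1$-ball and the simplex, where projections take nearly linear time, there are two consequences.

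- **If $d\ge T^2$, the optimal rate is attained at the cost of mirror descent per call**, up to logarithms. When each call is charged $d$ operations for its answer, the total time is therefore nearly optimal as well.
- **In every dimension, nearly linear work per call suffices to beat the classical rates.** Take $k=T\wedge\lfloor\sqrt d\rfloor$. Throughout the regime $T\le d$, the error is $\widetilde O(T^{-3/4})$ for Lipschitz objectives and $\widetilde O(T^{-5/2})$ for smooth ones.

Our algorithm is randomized. The lower bounds hold for randomized algorithms when $\kappa=1$ [MG26], and for all $\kappa$ when $(p,q)=(1,2)$ [LGD+26].

The table compares methods for a Euclidean $G$-Lipschitz function on the $\ell_1$-ball of radius $R$. Here $K=GR/\varepsilon$, and logarithms are omitted.

| Method | Oracle calls | Other operations |
|---|---|---|
| Mirror descent [NY83] | $K^2$ | $dK^2$ |
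| Cutting planes [JLSW20, OG26] | $d$ | $d^3$ |
| Max-regret strategy [BGMM26] | $K$ | exponential |
| Steiner-type centers [MG26, LGD+26] | $K$ | polynomially many convex programs |
| This work, $k=K$ | $K$ | $dK+K^3$ |
| This work, $k=K\wedge\sqrt d$ | $K+K^2/\sqrt d$ | $dK+\sqrt d\,K^2$ |

**Reweighting a bundle without reading it.** Ordinary regret bounds cannot certify a rate faster than $1/\sqrt T$. The max-regret of [BGMM26] avoids this barrier by allowing past subgradients to be reweighted in hindsight. Reweighting $k$ dense vectors takes $kd$ operations, and so does computing their inner products with a new vector. Paying this in every round would cancel the whole gain in the Lipschitz case. Our algorithm changes the weights in every round, but forms the full weighted sum only once per block of $k$ rounds.

Appendix A discusses further related work and the origin of the tools we use.

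### 1.1 Technical Overview

The proof has three steps. We reduce optimization to a game of cuts with a Euclidean margin. We then reduce that game to blocks of $k$ rounds, each of which must produce one cut with a much larger $\ell_p$-margin. Finally, we implement a block in time $\widetilde O(kd+k^3)$. We sketch the last step for $p=1$. The goal there is to find nonnegative weights, typically of order one, for which the weighted sum of $k$ adaptively chosen unit vectors has $\ell_\infty$-norm $\widetilde O(1)$.

**Head and tail.** Every coordinate starts in the tail, where we run online gradient descent with unit weights. A coordinate that accumulates too much gradient is promoted to the head. Only $O(k/\log k)$ coordinates are promoted. On the head we cancel the weighted gradient sum by adjusting the weights, which is a least-squares problem in at most $k$ variables.

**The effect of reweighting on the tail.** Changing the weights adds an error vector $e$ to the tail sum, which gradient descent has not seen. We include $\|e\|_2^2$ in the least-squares objective, so that few coordinates of $e$ can be large. We detect those coordinates by sampling, promote them, and pin them near their current values. The query point does not use $e$, so this dense vector need not be maintained.

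**A sampled Gram matrix.** The penalty on $e$ involves the Gram matrix of the tail vectors. We only need a quadratic form that dominates it and has a small diagonal. We estimate each new row by sampling $\widetilde O(k)$ coordinates. The sampling error depends on all partial sums of the reweighted vectors, so we also penalize the average squared norm of these partial sums. A matrix martingale argument then gives domination for all weight vectors at once, even against an adaptive oracle.

### 1.2 Further Results

For $\ell_1$-constrained least squares and logistic regression with input size $Z$, we obtain running time $\widetilde O(Z\varepsilon^{-1/3}+Z^{3/4}\varepsilon^{-1/2})$ under spectral normalization. Accelerated gradient descent takes $\widetilde O(Z\varepsilon^{-1/2})$. We also obtain a fast online classifier with $\widetilde O(1/\gamma)$ mistakes for $\ell_1$-bounded targets of margin $\gamma$, and a deterministic version of the main algorithm. See Section 5.

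## 2. Notation and Preliminaries

Let $B_p^d$ be the unit $\ell_p$-ball of $\mathbb R^d$, and let $p^*$ be the conjugate exponent of $p$. An unmarked norm is Euclidean. The vector $x_S$ agrees with $x$ on $S\subseteq[d]$ and is zero elsewhere. We count exact real operations, including comparisons, powers, logarithms and uniform random draws. The notation $\widetilde O$ hides polylogarithmic factors in $d$, $T$, the inverse failure probability and $2+G/(LR^{\kappa-1})$.

**Optimization setting and oracle.**

**Assumption 1.** Let $p,\kappa\in[1,2]$. The set $\mathcal X\subseteq RB_p^d$ is nonempty, closed and convex, with Euclidean projection $\Pi$. At $x\in\mathcal X$, the oracle returns $f(x)$ and a vector $g(x)$ such that $\|g(x)\|\le G$ and

$$
0\le f(y)-f(x)-\langle g(x),y-x\rangle\le L\|y-x\|^\kappa\qquad\text{for all }y\in\mathcal X.
\tag{1}
$$

The parameters are known. We write $f^*=\min_{\mathcal X}f$.

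A convex function with subgradients bounded by $G$ satisfies (1) with $\kappa=1$ and $L=2G$. Since $\|\cdot\|_q\le\|\cdot\|_2$ for $q\ge2$, the assumption also covers Lipschitz and Hölder-smooth objectives in every such $\ell_q$.

**From optimization to cuts.**

**Definition 2 (Cutting game).** In round $t$, the player chooses $x_t\in\mathbb R^d$ and the adversary returns a cut $g_t$ with $\|g_t\|\le1$. The adversary sees all randomness used so far. The player may stop after any round. A play *$\delta$-refutes* a set $U$ if, for every $u\in U$, some round satisfies $\langle g_t,x_t-u\rangle<\delta$.

The next lemma is a variant of the accelerated level arguments in [Lan15, MBGM26, LGD+26] that needs only projections. Each gradient gives either a descent step or a cut with margin $\delta$.

**Lemma 3 (Descend or cut).** Suppose a strategy $\delta$-refutes $RB_p^d$ within $T$ rounds with probability at least $1-\zeta$. Set

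$$
\varepsilon=4L(4\delta)^\kappa T^{1-\kappa},\qquad P=\lceil\log_2(2+2GR/\varepsilon)\rceil .
$$

Under Assumption 1, with probability at least $1-P\zeta$, one can find $y\in\mathcal X$ with $f(y)\le f^*+\varepsilon$. This takes $P$ plays of the strategy, $O(PT)$ oracle calls, $O(P^2T)$ projections and $O(P^2Td)$ further operations.

## 3. Reduction to a Margin Amplification Problem

We next split the cutting game into blocks. Each block must return an accuracy certificate in the spirit of [NOR10].

**Definition 4.** A *$(p,r)$-certificate* for a play is a vector of weights $a_t\ge0$ such that

$$
\sum_t a_t\big(\langle g_t,x_t\rangle-1\big)+r\Big\|\sum_t a_tg_t\Big\|_{p^*}<0 .
\tag{2}
$$

Suppose every cut has margin one with respect to a point $u$, that is, $\langle g_t,x_t-u\rangle\ge1$. Then (2) shows that $\bar g=\sum_ta_tg_t$ satisfies $\langle\bar g,-u\rangle>r\|\bar g\|_{p^*}$. The aggregated cut thus separates $u$ from the whole $\ell_p$-ball of radius $r$. Such cuts can be passed to the $p$-norm perceptron [GLS01, Gen03].

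**Proposition 5 (Block reduction).** Let $1<p\le2$. Suppose a strategy returns a $(p,r)$-certificate within $k$ rounds. Then $n$ successful runs of this strategy, suitably translated and scaled, $\delta$-refute $RB_p^d$ with

$$
\delta=\frac{R}{r\sqrt{(p-1)n}} .
$$

Each run needs $O(kd)$ additional operations, and only $O(d)$ numbers are kept between runs.

Lemma 3 and Proposition 5 are proved in Appendix B.

## 4. Fast Margin Amplification and the Optimization Rate

Fix the block length $k\ge1$ and a failure probability $\zeta\in(0,1)$. Set

$$
\eta=10^{-4},\qquad \lambda=\sqrt{12000\,\log(1+k^2)/\eta}.
$$

We have not tried to optimize constants.

**State.** The algorithm keeps a growing set $S\subseteq[d]$ of *promoted* coordinates. Cut $i$ receives a scale $s_i\ge1$ and is split into a head and a tail,

$$
g_i/s_i=h_i+b_i,\qquad h_i=(g_i/s_i)_S .
$$

The split uses the set $S$ at the time of the query and never changes afterwards. The cut also has a weight $\alpha_i$. Weights in the *live* set $B$ may change, and the others are *frozen*. Write $\beta=\alpha-\mathbf 1$ and

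$$
\theta=\sum_i\alpha_ih_i,\qquad v=\sum_ib_i,\qquad e=\sum_i\beta_ib_i,\qquad m_j=\sum_ib_{ij}^2 .
$$

Thus $\sum_i(\alpha_i/s_i)g_i=\theta+v+e$. Each $j\in S$ has a *pin* $\pi_j$, the value of $e_j$ when $j$ was promoted. The weights are governed by the quadratic function

$$
F(\alpha)=\sum_i\frac{\alpha_i}{s_i}\langle g_i,x_i\rangle+\frac k2\|\theta\|^2+\frac12\beta^\top Q\beta+\frac k2\sum_{j\in S}(e_j-\pi_j)^2 ,
$$

where $Q$ is the matrix of Lemma 6 below. Let $H$ be the Hessian of $F$, and let $H_B$ be its principal submatrix on $B$.

For a vector $h$ supported on $S$, its *leverage* is the cost of cancelling it with the live weights:

$$
\operatorname{lev}(h)=\min_{\operatorname{supp}\Delta\subseteq B}\Big\{\Delta^\top Q\Delta+k\Big\|h+\sum_i\Delta_ih_i\Big\|^2+k\Big\|\sum_i\Delta_i(b_i)_S\Big\|^2\Big\}.
\tag{3}
$$

This quantity is homogeneous of degree two in $h$. Finally, let $N$ count the truncated moves in step 4 below, and define the *energy*

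$$
E=\frac12\beta^\top Q\beta+\frac k2\sum_{j\in S}(e_j-\pi_j)^2+\frac\eta2\|v\|^2+\frac N8 .
$$

**Algorithm 1.** Start with $S=B=\varnothing$ and $N=0$. For $t=1,\dots,k$:

1. Query $x_t=-k\theta-\eta\,v_{[d]\setminus S}$ and receive $g_t$.
2. Set $s_t=\max\{1,10\sqrt{\operatorname{lev}((g_t)_S)}\}$ and form $h_t$ and $b_t$. Let $\Delta$ attain the minimum in (3) for $h_t$.
3. *Insertion move.* Replace $\alpha$ by $(\alpha+\Delta,1)$ and add $t$ to $B$. Extend $Q$ using $b_t$. Run Inspect.
4. *Newton moves.* While $\nabla_BF(\alpha)\neq0$, repeat the following. Compute $D=-H_B^{-1}\nabla_BF(\alpha)$. If $\|D\|\le1/2$, add $D$ to the live weights. Otherwise add $D/(2\|D\|)$ and increase $N$ by one. In either case, run Inspect.

**Inspect** has three parts.

- (a) Remove from $B$ every $i$ with $\alpha_i<1/2$. Its weight is frozen at its current value.
- (b) If $E\ge k$, stop the algorithm.
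- (c) Compute the estimates $\hat e_j$ of Lemma 7. Promote every $j\notin S$ with $\max\{|v_j|,\sqrt{m_j},|\hat e_j|\}\ge\lambda$. For each such $j$, compute $e_j$ exactly and set $\pi_j=e_j$.

On stopping, or after round $k$, return the weights $a_i=\alpha_i/s_i$.

**The randomized routines.** The following two lemmas replace the operations that would cost $kd$ per round.

**Lemma 6 (Sampled Gram matrix).** Let $b_1,\dots,b_k\in B_2^d$ arrive adaptively. One can build a symmetric matrix $Q$, appending one row and column per arrival in $\widetilde O(d+k^2)$ operations, such that $Q_{ii}\le1+7\eta$ for all $i$. With probability at least $1-\zeta/2$, at all times and for all $\beta$,

$$
\beta^\top Q\beta\ge\|\beta\|^2+\eta\Big\|\sum_i\beta_ib_i\Big\|^2 .
\tag{4}
$$

**Lemma 7 (Detecting large coordinates).** Spend $O(d)$ operations on each arriving vector $b_i\in B_2^d$, for $i\le k$. Then, given $\beta$ with $\|\beta\|^2\le2k$, one can compute $\hat e$ in $\widetilde O(d+k^2)$ operations such that $\|\hat e-\sum_i\beta_ib_i\|_\infty\le1$ with probability at least $1-\zeta/(20k)$.

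**The invariants.** Call a run *good* if (4) holds and every call to Lemma 7 with $\|\beta\|^2\le2k$ is accurate. The remaining analysis is deterministic.

**Lemma 8 (Energy inequality).** A good run makes at most $10k$ moves. After each move, $\alpha\ge0$ and

$$
\sum_ia_i\langle g_i,x_i\rangle+\frac k2\|\theta\|^2\le\frac k{100}-E .
\tag{5}
$$

**Lemma 9 (Few promotions).** In a good run, $\|v+e\|_\infty\le5\lambda$ after each move, and always $|S|\le12k/(\eta\lambda^2)\le k$.

**Lemma 10 (Few rescaled cuts).** If a good run completes $k$ rounds without stopping in (b), then at most $k/2$ of the final live cuts have $s_i>1$.

These lemmas give the required certificate.

**Theorem 11 (Margin amplification).** Against every adversary, with probability at least $1-\zeta$, the output of Algorithm 1 is a $(p,r_p)$-certificate for all $p\in[1,2]$ simultaneously, where

$$
r_p=\frac{k^{1/p}}{1000\lambda}=\Omega\left(\frac{k^{1/p}}{\sqrt{1+\log k}}\right).
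$$

The algorithm uses at most $k$ rounds, $\widetilde O(kd+k^3)$ operations and $O(kd+k^2)$ memory cells.

The proofs are in Appendices C and D. Combining the theorem with the two reductions gives our main result.

**Theorem 12 (First-order optimization bound).** Under Assumption 1, let $1\le k\le T$ be integers. There is a randomized algorithm that, with probability at least $1-\zeta$, returns $\hat x\in\mathcal X$ with

$$
f(\hat x)-f^*\le C\,\frac{LR^\kappa\,(1+\log k)^\kappa}{T^{\frac{3\kappa}2-1}\,k^{\kappa(\frac1p-\frac12)}},
$$

where $C$ is universal. It uses $\widetilde O(T)$ oracle calls and projections, $\widetilde O(T(d+k^2))$ further operations, and $O(kd+k^2)$ memory cells. The bound on the number of oracle calls does not depend on $d$.

## 5. Further Results

### 5.1 Running times on the $\ell_1$-ball and the simplex

Projection onto either set takes $O(d\log d)$ operations by sorting.

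**Corollary 13.** Let $\mathcal X$ be the $\ell_1$-ball or the simplex of radius $R$. With high probability, an $\varepsilon$-minimizer can be computed within the following bounds.

1. Suppose $f$ is convex with subgradients of norm at most $G$, and let $K=GR/\varepsilon\ge1$. Then $\widetilde O(K+K^2/\sqrt d)$ oracle calls and $\widetilde O(dK+\sqrt d\,K^2)$ operations suffice.
2. Suppose $f$ is convex and $L$-smooth, an oracle call costs $O(Z)$ operations with $Z\ge d$, and $K=LR^2/\varepsilon\ge1$. Then the total time is $\widetilde O(ZK^{1/3}+Z^{3/4}K^{1/2})$.

*Proof.* Apply Theorem 12 with $p=1$. In the first case take $k=\lceil K\wedge\sqrt d\rceil$ and $T=\widetilde\Theta(K^2/k)$. In the second take $k=\lceil K^{1/3}\wedge\sqrt Z\rceil$ and $T=\widetilde\Theta(\sqrt{K/k})$. In both cases we may take $T\ge k$. The work per call is $\widetilde O(d)$ and $\widetilde O(Z)$, respectively. ∎

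The second part applies to $\frac12\|Ax-y\|^2$ and to the logistic loss. There $L=O(\|A\|_{\mathrm{op}}^2)$, and $Z$ is $\operatorname{nnz}(A)$ plus the dimensions of $A$. The improvement over the $ZK^{1/2}$ bound of accelerated gradient descent [Nes83, BT09] is a factor $K^{1/6}\wedge Z^{1/4}$, up to logarithms. This comparison concerns bounds in terms of the spectral norm. Entropic and coordinate methods depend on other matrix parameters, which can be more favorable on particular inputs.

### 5.2 Online classification

Suppose examples $z_t\in B_2^d$ and labels $y_t\in\{\pm1\}$ satisfy $y_t\langle u,z_t\rangle\ge\gamma$ for some $u\in B_1^d$. Choose $k=\widetilde O(1/\gamma)$ so that $r_1\ge1/\gamma$. Predict with the current query $x$ of Algorithm 1, and on a mistake return the cut $g=-y_tz_t$.

Every such cut satisfies $\langle g,x-u/\gamma\rangle\ge1$, so no $(1,r_1)$-certificate exists. By Theorem 11, with high probability the algorithm never terminates. It therefore makes $\widetilde O(1/\gamma)$ mistakes, with total update time $\widetilde O(d/\gamma+1/\gamma^3)$. The corresponding bounds for the perceptron are $1/\gamma^2$ and $d/\gamma^2$.

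### 5.3 A deterministic version

Randomness enters only through Lemmas 6 and 7. We may instead take $Q=I+\eta(\langle b_i,b_{i'}\rangle)_{i,i'}$ and compute $e$ exactly. Every run is then good. This gives a deterministic algorithm with the error and oracle bounds of Theorem 12 and $\widetilde O(Tk(d+k))$ operations.

## 6. Conclusion

For $p<2\le q$, we have shown that the gain from nondual geometry survives when arithmetic is counted. On the $\ell_1$-ball and the simplex, it improves the running-time bounds of mirror descent and accelerated gradient descent by polynomial factors. When $d\ge T^2$, it gives optimal rates at nearly linear cost per call.

Two questions remain open. For $T\le d\ll T^2$, we obtain either the optimal rate or nearly linear cost per call, and we do not know whether both are possible at once. Our Gram matrix argument is also Euclidean, and does not cover $p<q<2$. Our bounds are amortized, assume exact arithmetic and have large constants, so we make no claim about practical performance.

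## Appendix A. Further Related Work

**Nondual optimization.** The closest results are [BGMM26, MG26, MBGM26, LGD+26]. They establish the oracle exponents that we recover at $k=T$, and the first three also treat $q<2$. Our contribution is the running time and the tradeoff in $k$. Ouyang [Ouy26] obtained the rate $1/T^3$ for quadratics on the $\ell_1$-ball by learning a model of the Hessian, and [LGD+26] extended that method to $\ell_p$-balls. Splitting coordinates into a head and a tail appears in [Ouy26, MG26].

**Cutting-plane methods.** Inserting cuts at a fixed small leverage and counting them with a determinant goes back to Vaidya [Vai96]; see also [AV95, JLSW20]. Obozov and Gasnikov [OG26] give a deterministic method with $O(d^2)$ work per iteration. Their deleted cuts leave a linear term behind, much as our frozen cuts do, and they also use a descent-or-cut alternative for smooth objectives. These methods maintain $d\times d$ matrices. We apply the determinant argument only to the promoted coordinates.

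**Sampling.** The estimator in Lemma 7 is the $\ell_2$-sampling estimator used in sublinear optimization [CHW12]. Detecting large coordinates to avoid a full matrix-vector product is also central to fast solvers for tall linear programs [BLSS20]. A fixed linear sketch can fail on adaptive inputs [HW13], which is why Lemma 6 samples afresh in each round. Its proof uses Tropp's matrix Laplace transform method [Tro11, Tro12].

## Appendix B. Proofs for the Reductions

**Proof of Lemma 3.** Fix a minimizer $u$. Start at any $y\in\mathcal X$, so that $f(y)-f^*\le2GR\le2^P\varepsilon$. We run phases with targets $\varepsilon'=2^{P-1}\varepsilon,\dots,2\varepsilon,\varepsilon$. A phase starts with $f(y)-f^*\le2\varepsilon'$ and consists of one play of the cutting game. Let $\tau=1/T$. We answer a query $x$ as follows.

1. Let $\bar x=\Pi(x)$. If $\|x-\bar x\|\ge\delta$, return the unit vector in direction $x-\bar x$.
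2. Call the oracle at $w=(1-\tau)y+\tau\bar x$, and set $\ell(\cdot)=f(w)+\langle g(w),\cdot-w\rangle$. Starting from $\nu=8\delta R/\varepsilon'$, halve $\nu$ until $z=\Pi(\bar x-\nu g(w))$ satisfies $\|z-\bar x\|\le4\delta$.
3. If $\ell(z)\le f(y)-\varepsilon'/2$, replace $y$ by $y^+=(1-\tau)y+\tau z$, evaluate $f$ there, and go to step 2.
4. Otherwise return the unit vector in direction $\bar x-z$, or zero if $z=\bar x$.

*Cost.* Since $\|z-\bar x\|\le\nu G$, step 2 makes at most $P$ halvings. In step 3 we have $\|y^+-w\|\le4\tau\delta$, so (1) gives

$$
f(y^+)\le(1-\tau)\ell(y)+\tau\ell(z)+L(4\tau\delta)^\kappa\le f(y)-\frac{\tau\varepsilon'}2+\frac{\tau\varepsilon}4\le f(y)-\frac{\varepsilon'}{4T}.
$$

A phase therefore has at most $8T$ descent steps and at most $T$ cuts. This gives the stated counts.

*Correctness.* Suppose the phase ends with $f(y)>f^*+\varepsilon'$. Then this inequality held throughout the phase. We show that every returned cut $g$ satisfies $\langle g,x-u\rangle\ge\delta$, so the play fails to $\delta$-refute $RB_p^d$. For step 1 this follows from $\langle x-\bar x,\bar x-u\rangle\ge0$.

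In step 4 we have $\ell(z)>f^*+\varepsilon'/2\ge\ell(u)+\varepsilon'/2$. The optimality condition for the projection $z$ gives

$$
\langle\bar x-z,z-u\rangle\ge\nu\langle g(w),z-u\rangle>\nu\varepsilon'/2 .
\tag{6}
$$

We claim that $\|\bar x-z\|>2\delta$. If $\nu$ was never halved, this follows from (6) and $\|z-u\|\le2R$. Otherwise let $z'$ be the projection for step size $2\nu$, and put $a=\bar x-z$ and $a'=\bar x-z'$. The two projection conditions give

$$
\langle a-\nu g(w),a-a'\rangle\le0,\qquad\langle a'-2\nu g(w),a'-a\rangle\le0 .
$$

Adding twice the first to the second yields $2\|a\|^2+\|a'\|^2\le3\|a\|\|a'\|$. Hence $\|a\|\ge\|a'\|/2>2\delta$, as claimed. For $g=a/\|a\|$ we conclude that

$$
\langle g,x-u\rangle=\langle g,x-\bar x\rangle+\|a\|+\langle g,z-u\rangle>-\delta+2\delta=\delta .
$$

Each phase thus fails with probability at most $\zeta$, and a union bound finishes the proof. ∎

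**Proof of Proposition 5.** Let $\psi(w)=\frac12\|w\|_{p^*}^2$. We use the standard smoothness inequality [BCL94]

$$
\psi(w+z)\le\psi(w)+\langle\nabla\psi(w),z\rangle+\frac{\|z\|_{p^*}^2}{2(p-1)} .
$$

Start with $w=0$. In each run, set $o=\nabla\psi(w)$, and play $o+\delta x_t$ whenever the strategy proposes $x_t$. At the end of the run compute $\bar g=\sum_ta_tg_t$. If $\bar g=0$, stop. Otherwise update

$$
w\leftarrow w-(p-1)\delta r\,\bar g/\|\bar g\|_{p^*}.
$$

Suppose some $u\in RB_p^d$ satisfies $\langle g_t,o+\delta x_t-u\rangle\ge\delta$ in all rounds of all runs. By (2), each run then has

$$
\langle\bar g,o-u\rangle\ge-\delta\sum_ta_t(\langle g_t,x_t\rangle-1)>\delta r\|\bar g\|_{p^*}.
$$

In particular $\bar g\ne0$. Consider the potential $\psi(w)-\langle w,u\rangle+\frac12\|u\|_p^2$. It is nonnegative and is initially at most $R^2/2$. By smoothness, each run decreases it by more than $(p-1)\delta^2r^2/2=R^2/(2n)$. This is impossible for $n$ runs. ∎

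## Appendix C. Proofs of Theorems 11 and 12

We prove the two theorems first, and Lemmas 8–10 afterwards. In a good run, (4) gives $H\succeq Q\succeq I$ and

$$
E\ge\frac12\|\beta\|^2+\frac\eta2\big(\|e\|^2+\|v\|^2\big)+\frac k2\sum_{j\in S}(e_j-\pi_j)^2+\frac N8 .
\tag{7}
$$

**Proof of Theorem 11.** To define the algorithm on all runs, let it abort if $H_B$ ceases to be positive definite, or if it would exceed $10k$ moves or $k$ promotions. There are then at most $10k$ calls to Lemma 7. By Lemmas 6 and 7, the run is good with probability at least $1-\zeta$. A good run does not abort, by Lemmas 8 and 9. Fix such a run.

*The certificate.* Let $r=r_p$. Since $p^*\ge2$,

$$
r\|\theta\|_{p^*}-\frac k2\|\theta\|^2\le\frac{r^2}{2k}\le\frac k{1000}.
$$

For every vector $z$,

$$
\|z\|_{p^*}\le\|z\|_\infty^{1-2/p^*}\|z\|^{2/p^*}\le k^{1/p^*}\big(\|z\|_\infty+\|z\|/\sqrt k\big).
$$

Lemma 9 gives $\|v+e\|_\infty\le5\lambda$, and (7) gives $\|v+e\|\le2\sqrt{E/\eta}$. Using $\lambda\sqrt\eta\ge1$, we obtain

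$$
r\|v+e\|_{p^*}\le\frac k{1000\lambda}\left(5\lambda+2\sqrt{\frac E{\eta k}}\right)\le\frac k{200}+\frac{k+E}{1000}.
$$

Recall that $\sum_ia_ig_i=\theta+v+e$. Combining these bounds with (5), the left side of (2) is at most

$$
\frac k{50}-\frac E2-\sum_ia_i .
\tag{8}
$$

If the algorithm stopped in (b), then $E\ge k$ and (8) is negative.

Otherwise, by Lemma 10, at least $k/2$ cuts are either frozen or live with $s_i=1$. A frozen cut has $\beta_i^2>1/4$, so it contributes at least $1/16$ to $E/2$ by (7). A live cut with $s_i=1$ has $a_i\ge1/2$. Hence (8) is at most $k/50-k/32<0$.

*The cost.* We store the cuts, the scalars $\langle g_i,x_i\rangle$, the vectors $v$ and $m$, and the matrices $Q$, $H$ and $H_B^{-1}$. Since $|S|\le k$, we can compute $\theta$, $e_S$, $\nabla F$, $E$ and the next query in $O(d+k^2)$ operations. The minimizer in (3) is

$$
\Delta=-kH_B^{-1}(\langle h_i,h\rangle)_{i\in B}.
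$$

Leverages and Newton directions therefore cost $O(k^2)$.

The matrices change in three ways.

- An insertion appends a row to $H$, with entries $Q_{ti}+k\langle h_t,h_i\rangle$. The pins contribute nothing because $(b_t)_S=0$.
- Freezing a cut deletes a row and column of $H_B$.
- Promoting $j$ adds the rank-one matrix $k(b_{ij}b_{i'j})_{i,i'}$ to $H$.

Each kind of change occurs at most $k$ times. Each updates the inverse in $O(k^2)$ operations, by the block inverse or Sherman–Morrison formula. With Lemmas 6 and 7, the at most $10k$ moves cost $\widetilde O(kd+k^3)$ in total. ∎

**Proof of Theorem 12.** Let $\bar p=\max\{p,\,1+1/(1+\log k)\}\in(1,2]$. Then $B_p^d\subseteq B_{\bar p}^d$. Also $1/p-1/\bar p\le1/(1+\log k)$, so $k^{1/\bar p}\ge k^{1/p}/3$.

Apply Proposition 5 with exponent $\bar p$ and $n=\lfloor T/k\rfloor\ge T/(2k)$ runs of Algorithm 1. Within $T$ rounds, the resulting strategy $\delta$-refutes $RB_p^d$ with

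$$
\delta=\frac{1000\lambda R}{k^{1/\bar p}\sqrt{(\bar p-1)n}}=O\left(\frac{R\,(1+\log k)}{\sqrt T\,k^{1/p-1/2}}\right).
$$

It uses $n\cdot\widetilde O(kd+k^3)=\widetilde O(T(d+k^2))$ operations. Lemma 3 now gives the claimed error, with $P=O(\log(2+TG/(LR^{\kappa-1})))$. We run each block with failure probability $\zeta/(Pn)$, which affects only logarithmic factors in the operation count. ∎

**Proof of Lemma 8.** We first check that $\nabla_BF=0$ at the start of every round. This holds after a full Newton move. Removing indices from $B$ preserves it. So does a promotion, because the new pin term has zero value and zero gradient at the current $\alpha$. In particular, each round has at most one full Newton move.

Before every move, the live weights are at least $1/2$. A Newton move has norm at most $1/2$. An insertion has $\|\Delta\|^2\le\operatorname{lev}(h_t)\le1/100$. Thus $\alpha\ge0$.

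By (7), the algorithm stops at the latest when $N=8k$. There are also at most $k$ insertions and $k$ full Newton moves, which gives at most $10k$ moves.

It remains to bound

$$
W=F(\alpha)+\frac\eta2\|v\|^2+\frac N8=\sum_ia_i\langle g_i,x_i\rangle+\frac k2\|\theta\|^2+E .
$$

Initially $W=0$, and Inspect leaves $W$ unchanged. A full Newton move does not increase $W$. A truncated move has step size $\tau=1/(2\|D\|)<1$ and decreases $F$ by

$$
(\tau-\tau^2/2)\,D^\top H_BD\ge\frac\tau2\|D\|^2=\frac{\|D\|}4>\frac18 .
$$

So it does not increase $W$ either.

Consider the insertion of cut $t$, and let $\theta$, $v$ and $H$ denote their values before it. The new coordinate has $\beta_t=0$, so the new row of $Q$ and the vector $b_t$ do not affect the last two terms of $F$. Since $\nabla_BF=0$, the function $F$ increases by

$$
\frac12\Delta^\top H\Delta+\langle h_t+b_t,x_t\rangle+k\Big\langle\theta+\sum_{i<t}\Delta_ih_i,\,h_t\Big\rangle+\frac k2\|h_t\|^2 .
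$$

The choice of $x_t$ gives $\langle h_t,x_t\rangle=-k\langle\theta,h_t\rangle$ and $\langle b_t,x_t\rangle=-\eta\langle b_t,v\rangle$. The increase of $F$ therefore equals $\frac12\operatorname{lev}(h_t)-\eta\langle b_t,v\rangle$. Adding the change in $\frac\eta2\|v\|^2$, we find that $W$ increases by

$$
\frac12\operatorname{lev}(h_t)+\frac\eta2\|b_t\|^2\le\frac1{100}.
$$

Summing over the insertions proves (5). ∎

**Proof of Lemma 9.** Part (c) of Inspect runs only when $E<k$. At such a time, (7) gives

$$
\|\beta\|^2<2k,\qquad\|v\|^2+\|e\|^2<2k/\eta,\qquad|e_j-\pi_j|<\sqrt2\quad(j\in S).
\tag{9}
$$

In particular the estimates $\hat e_j$ are accurate. After (c), every $j\notin S$ satisfies $|v_j|<\lambda$, $\sqrt{m_j}<\lambda$ and $|e_j|<\lambda+1$.

One move increases $|v_j|$ and $\sqrt{m_j}$ by at most one, and both are constant after $j$ is promoted. Hence they never exceed $\lambda+1$. A move changes $\beta$ by at most $1/2$ in norm, so by Cauchy–Schwarz it changes $e_j$ by at most $(\lambda+1)/2$.

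Since $\lambda\ge5$, it follows that $|e_j|\le2\lambda$ up to and including the promotion of $j$. Thus $|\pi_j|\le2\lambda$. After any later move, (9) at the preceding inspection gives

$$
|e_j|\le2\lambda+\sqrt2+(\lambda+1)/2\le3\lambda .
$$

This proves $\|v+e\|_\infty\le5\lambda$.

For the size of $S$, consider the end of any execution of (c). Each $j\in S$ has $|v_j|\ge\lambda$, or $m_j\ge\lambda^2$, or $|\pi_j|\ge\lambda-1$. In the last case $|e_j|\ge\lambda-1-\sqrt2\ge\lambda/2$. Since $\sum_jm_j\le k$,

$$
|S|\,\frac{\lambda^2}4\le\|v\|^2+\|e\|^2+\sum_jm_j\le\frac{3k}\eta .\qquad∎
$$

**Proof of Lemma 10.** Let $J$ be the set of final live cuts with $s_i>1$. Each $i\in J$ had $\operatorname{lev}(h_i)=1/100$ when it was inserted. All earlier members of $J$ were live at that time.

Take the final $Q$, $S$ and $H$. By Lemma 6, $Q-I$ is the Gram matrix of vectors $\phi_i$ with $\|\phi_i\|^2\le7\eta$. Writing $\mathbf u_i$ for the standard basis of $\mathbb R^k$, the matrix $H$ is the Gram matrix of the vectors

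$$
z_i=\big(\mathbf u_i,\ \phi_i,\ \sqrt k\,h_i,\ \sqrt k\,(b_i)_S\big).
$$

*Lower bound on $\det H_J$.* Fix $i\in J$, and let $\Delta$ be supported on the earlier members of $J$. Let $S_i\subseteq S$ be the promoted set at query $i$, so that $(b_i)_{S_i}=0$. In the last block of $z_i+\sum_{i'}\Delta_{i'}z_{i'}$, keep only the coordinates in $S_i$. Separate the unit coordinate $\mathbf u_i$. Apart from the term $\phi_i$, the squared norm of the remaining vector is exactly the objective in (3) at time $i$, which is at least $1/100$. The triangle inequality gives

$$
\Big\|z_i+\sum_{i'}\Delta_{i'}z_{i'}\Big\|^2\ge1+\big(0.1-\sqrt{7\eta}\big)^2\ge\exp(0.005).
$$

By Gram–Schmidt, $\log\det H_J\ge0.005\,|J|$.

*Upper bound on $\det H_J$.* The matrix $H_J-Q_J$ is positive semidefinite, with rank at most $2|S|$ and trace at most $k^2$. Using $Q_J\succeq I$ and Hadamard's inequality,

$$
\log\det H_J\le\log\det Q_J+2|S|\log(1+k^2)\le0.0007\,|J|+2|S|\log(1+k^2).
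$$

Together with Lemma 9, the two bounds give

$$
|J|\le500\,|S|\log(1+k^2)\le\frac{6000\,k\log(1+k^2)}{\eta\lambda^2}=\frac k2 .\qquad∎
$$

## Appendix D. Proofs for the Sampling Routines

We use two published facts.

**Fact 14** ([Tro12, Theorem 1.6], for column vectors). Let $Z_j\in\mathbb R^k$ be independent and centered, with $\|Z_j\|\le b$ and $\sum_j\mathbb E\|Z_j\|^2\le\sigma^2$. Then

$$
\Pr\Big[\Big\|\sum_jZ_j\Big\|\ge x\Big]\le(k+1)\exp\left(-\frac{x^2/2}{\sigma^2+bx/3}\right).
$$

**Fact 15** ([Tro12, Corollary 3.3]). For a fixed symmetric matrix $Y$ and a bounded random symmetric matrix $X$,

$$
\mathbb E\operatorname{tr}\exp(Y+X)\le\operatorname{tr}\exp\big(Y+\log\mathbb E\exp X\big).
$$

**Proof of Lemma 6.** If the sequence stops early, pad it with zero vectors. It suffices to prove (4) for the final matrix, since earlier matrices are its leading principal submatrices. Set

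$$
\Lambda=\log(8k^2/\zeta),\qquad M=3k\Lambda^2,\qquad w_t=2-t/k .
$$

*Construction.* When $b_t$ arrives, let $m_j=\sum_{i<t}b_{ij}^2$ and

$$
\omega_j=\min\{1,\ Mb_{tj}^2+Mm_j/k\}.
$$

Independently for each $j$ with $b_{tj}\ne0$, set $\hat b_{tj}=b_{tj}/\omega_j$ with probability $\omega_j$. All other entries of $\hat b_t$ are zero. Define

$$
Q_{tt}=1+\eta\big(5+w_t\|b_t\|^2\big),\qquad Q_{ti}=Q_{it}=\eta w_t\langle\hat b_t,b_i\rangle\quad(i<t).
$$

Then $Q_{tt}\le1+7\eta$. Since $\sum_j\omega_j\le2M$, a Chernoff bound shows that $\hat b_t$ has at most $4M$ nonzero entries, except with probability $\exp(-2M/3)\le\exp(-\Lambda)$. We declare failure otherwise. The new row thus costs $O(d+kM)$ operations.

*The error in one row.* Let $\mathbb E_t$ denote expectation conditional on the past and on $b_t$. Put $\xi=\hat b_t-b_t$. Let $\rho_t\in\mathbb R^k$ have entries $\langle\xi,b_i\rangle$ for $i<t$ and zeros elsewhere. For $\beta\in\mathbb R^k$, write $y_t=\sum_{i\le t}\beta_ib_i$.

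Conditionally, the $\xi_j$ are independent and centered, with $\mathbb E_t\xi_j^2\le1/M$. Therefore

$$
\beta^\top\big(\mathbb E_t\rho_t\rho_t^\top\big)\beta\le\|y_{t-1}\|^2/M\qquad\text{for all }\beta.
\tag{10}
$$

Moreover, $\rho_t=\sum_j\xi_j(b_{ij})_{i<t}$, and the sum of the second moments of these terms is at most $k/M$. The $j$th term vanishes if $\omega_j=1$ or $b_{tj}=0$. Otherwise, by the AM–GM inequality, its norm is at most

$$
\frac{|b_{tj}|\sqrt{m_j}}{\omega_j}\le\frac{\sqrt k}{2M}.
$$

Fact 14 with $x=\Lambda^{-1/2}\le1$ gives

$$
\Pr\big[\|\rho_t\|^2>1/\Lambda\big]\le(k+1)\exp\left(-\frac{3M}{7k\Lambda}\right)\le(k+1)\exp(-\Lambda).
$$

*The error in all rows.* Let $X_t=\Lambda\rho_t\rho_t^\top$ if $\|\rho_t\|^2\le1/\Lambda$, and let $X_t=0$ otherwise. Since $0\preceq X_t\preceq I$, we have $\exp X_t\preceq I+2X_t$. Hence $\log\mathbb E_t\exp X_t\preceq2\,\mathbb E_tX_t$. Applying Fact 15 conditionally for $t=k,\dots,1$, and using monotonicity of the trace exponential, we get

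$$
\mathbb E\operatorname{tr}\exp\Big(\sum_{t\le k}(X_t-2\,\mathbb E_tX_t)\Big)\le k .
$$

By Markov's inequality, $\sum_tX_t\preceq2\sum_t\mathbb E_tX_t+\Lambda I$, except with probability $k\exp(-\Lambda)$.

The failure events above have total probability at most $(k^2+3k)\exp(-\Lambda)\le\zeta/2$. Outside them, (10) gives, simultaneously for all $\beta$,

$$
\sum_t\langle\rho_t,\beta\rangle^2\le\frac2M\sum_{t<k}\|y_t\|^2+\|\beta\|^2\le\frac1k\sum_{t<k}\|y_t\|^2+\|\beta\|^2 .
\tag{11}
$$

*Domination.* By the definition of $Q$,

$$
\frac{\beta^\top Q\beta-\|\beta\|^2}\eta=5\|\beta\|^2+\sum_tw_t\big(\|y_t\|^2-\|y_{t-1}\|^2\big)+2\sum_tw_t\beta_t\langle\rho_t,\beta\rangle .
$$

Summation by parts shows that the middle sum equals $\|y_k\|^2+\frac1k\sum_{t<k}\|y_t\|^2$. Since $1\le w_t\le2$, the last term is at least $-4\|\beta\|^2-\sum_t\langle\rho_t,\beta\rangle^2$. By (11), the right side is at least $\|y_k\|^2$, which is (4). ∎

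**Proof of Lemma 7.** For each coordinate $j$, store the prefix sums of $(b_{ij}^2)_i$, and let $m_j$ be their total. This costs $O(d)$ per arrival. If $m_j=0$, set $\hat e_j=0$.

Otherwise, binary search lets us draw $i$ with probability $b_{ij}^2/m_j$ in $O(1+\log k)$ operations. The variable $Y=\beta_im_j/b_{ij}$ satisfies

$$
\mathbb EY=\sum_i\beta_ib_{ij},\qquad\mathbb EY^2\le m_j\|\beta\|^2\le2km_j .
$$

By Chebyshev's inequality, the average of $\lceil8km_j\rceil$ independent copies has error at most one with probability at least $3/4$. Let $\hat e_j$ be the median of $O(\log(2kd/\zeta))$ such averages. A Chernoff bound and a union bound over $j$ give the stated probability. Each repetition uses at most $\sum_j\lceil8km_j\rceil\le d+8k^2$ samples. The samples are fresh, so the guarantee holds conditionally on any earlier history. ∎

## References

[AV95] D. S. Atkinson and P. M. Vaidya. A cutting plane algorithm for convex programming that uses analytic centers. *Mathematical Programming*, 1995.

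[BCL94] K. Ball, E. A. Carlen and E. H. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. *Inventiones Mathematicae*, 1994.

[BGMM26] B. Bullins, C. Guzmán, D. Martínez-Rubio and M. Molina. The first-order oracle complexity of Lipschitz convex optimization in nondual settings. arXiv:2609.20687, 2026.

[BLSS20] J. van den Brand, Y. T. Lee, A. Sidford and Z. Song. Solving tall dense linear programs in nearly linear time. *STOC*, 2020.

[BT09] A. Beck and M. Teboulle. A fast iterative shrinkage-thresholding algorithm for linear inverse problems. *SIAM Journal on Imaging Sciences*, 2009.

[CHW12] K. L. Clarkson, E. Hazan and D. P. Woodruff. Sublinear optimization for machine learning. *Journal of the ACM*, 2012.

[Gen03] C. Gentile. The robustness of the $p$-norm algorithms. *Machine Learning*, 2003.

[GLS01] A. J. Grove, N. Littlestone and D. Schuurmans. General convergence results for linear discriminant updates. *Machine Learning*, 2001.

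[GN15] C. Guzmán and A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. *Journal of Complexity*, 2015.

[Guz15] C. Guzmán. Open problem: The oracle complexity of smooth convex optimization in nonstandard settings. *COLT*, 2015.

[HW13] M. Hardt and D. P. Woodruff. How robust are linear sketches to adaptive inputs? *STOC*, 2013.

[JLSW20] H. Jiang, Y. T. Lee, Z. Song and S. C.-w. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. *STOC*, 2020.

[Lan15] G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. *Mathematical Programming*, 2015.

[LGD+26] T. Loginov, A. Gasnikov, Y. Dorn, A. Shestakov, N. Tupitsa, O. Osmanov and D. Dvinskikh. The complexity of convex optimization with mismatched geometry. arXiv:2609.32910, 2026.

[MBGM26] D. Martínez-Rubio, B. Bullins, C. Guzmán and M. Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880, 2026.

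[MG26] D. Martínez-Rubio and C. Guzmán. Stable movement for nondual Lipschitz convex optimization: Efficiency and nearly optimal oracle rates. arXiv:2609.20701, 2026.

[Nes83] Y. Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. *Soviet Mathematics Doklady*, 1983.

[NOR10] A. Nemirovski, S. Onn and U. G. Rothblum. Accuracy certificates for computational problems with convex structure. *Mathematics of Operations Research*, 2010.

[NY83] A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.

[OG26] M. Obozov and A. Gasnikov. Optimal oracle complexity across all dimensions with quadratic work per iteration. arXiv:2612.37288, 2026.

[Ouy26] Y. Ouyang. An $O(1/T^3)$ algorithm for minimizing convex quadratic functions over the $L_1$ ball. arXiv:2609.10314, 2026.

[Tro11] J. A. Tropp. Freedman's inequality for matrix martingales. *Electronic Communications in Probability*, 2011.

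[Tro12] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Foundations of Computational Mathematics*, 2012.

[Vai96] P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. *Mathematical Programming*, 1996.
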